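\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}

\title[Maximum agreement subtrees of split trees]
{Maximum agreement subtrees of random split trees have a scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\Q{\operatorname{\mathbb Q}}
\newcommand\Var{\operatorname{Var}}
\newcommand\R{\mathbb R}
\newcommand\cP{\mathcal P}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cT{\mathcal T}
\newcommand\gam{\gamma}
\newcommand\eps{\varepsilon}
\newcommand\go{\omega}
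\newcommand\gs{\sigma}
\newcommand\gd{\delta}
\newcommand\norm[1]{\lVert#1\rVert}
\newcommand\ett{\boldsymbol1}
\newcommand\bM{\overline M}
\newcommand\bZ{\overline Z}

\begin{document}

\begin{abstract}
We consider two independent Yule--Harding trees with $n$ labelled leaves. We show that the size of their maximum agreement subtree, divided by $n^\gam$, converges almost surely and with all moments to a positive, non-constant random variable, for some exponent $0.467<\gam<1/2$. The same holds, with an exponent in $(0,1/2)$, for random split trees with finite branching and continuous splits. This includes Aldous's beta-splitting trees with parameter $\beta>-1$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

This paper finds the asymptotic size of the maximum agreement subtree of two independent random split trees. The main example is the Yule--Harding tree of phylogenetics, for which the order of magnitude has been open since the work of Bryant, McKenzie and Steel \cite{BMS}. We show that the size is asymptotically $Wn^\gam$, where $W$ is random and $\gam$ is strictly smaller than $1/2$.

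Recall that a \emph{phylogenetic tree} on a finite set $A$ is an unordered rooted tree whose leaves are labelled bijectively by $A$, and in which no node has exactly one child. For $B\subseteq A$, the restriction $T|_B$ is obtained by keeping the paths from the root to the leaves in $B$ and suppressing all nodes with one child. We call $B$ an \emph{agreement set} for two trees $T$ and $T'$ on $A$ if $T|_B=T'|_B$. The common restriction to a largest agreement set is a \emph{maximum agreement subtree}. Its number of leaves is a standard measure of how similar two evolutionary trees are, and to interpret it one needs its size for unrelated trees.

There are two usual models of unrelated binary trees. In the \emph{Yule--Harding model}, a tree is grown by repeatedly giving two children to a uniformly random leaf, and the $n$ leaves are then labelled in uniformly random order. In the \emph{uniform model}, all binary phylogenetic trees on $\{1,\dots,n\}$ are equally likely. Simulations in \cite{BMS} suggested a power law with exponent near $1/2$. For the Yule--Harding model, Bernstein, Ho, Long, Steel, St.~John and Sullivant \cite{Bernstein} proved that the expected size is $\Omega(n^{0.344})$ and $O(n^{1/2})$, and left the correct order open. The order is $n^{1/2}$ when two trees of the same shape are labelled independently \cite{MS}. For the uniform model, Aldous \cite{Aldous22} and Khezeli \cite{Khezeli} proved lower bounds, with exponents $0.366$ and $0.446$, and Budzinski and S\'enizergues \cite{BS} proved an upper bound $n^{1/2-\eps}$. As far as we know, the existence of an exponent has not been proved in either model. (Largest common subtrees of \emph{unlabelled} trees are a different problem; see \cite{Angel,Baumler}.)

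Our starting point is the view of growing trees taken by Janson \cite{Janson}. He showed that the linear preferential attachment trees, with weights $\chi k+\rho$, are random split trees in the sense of Devroye \cite{Devroye}, so that they may be built from independent samples in a fixed random environment. He deduced an almost sure limit, satisfying a linear fixed point equation, for the number of common ancestors summed over all pairs of nodes. The Yule--Harding shape is the case $\chi=-1$, $\rho=2$, with the external nodes as leaves \cite[Section 6]{Janson}. We prove a limit theorem of the same kind for a functional that involves two trees and a global optimization.

We use the following version of split trees, with all balls in the leaves. Let $2\le b<\infty$ and let $\cP=(P_1,\dots,P_b)$ be a random probability vector, the \emph{split vector}. We assume throughout that
\begin{equation}\label{A}
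 P_i>0 \text{ a.s.\ for every $i$, and $P_1/P_2$ has no atoms.}
\end{equation}
Let $\cT_b$ be the infinite $b$-ary tree, whose nodes are the finite strings of $1,\dots,b$. Each node $u$ gets an independent copy $\cP^{(u)}$ of $\cP$. Let $I_\emptyset:=[0,1)$, and divide each $I_u$ into intervals $I_{u1},\dots,I_{ub}$ in the proportions $\cP^{(u)}$. Let $x_1,x_2,\dots$ be i.i.d.\ uniform points in $[0,1)$. Ball $k$ moves down through the nodes $u$ with $x_k\in I_u$. We stop each of the first $n$ balls at the first node where it is alone, and suppress the nodes with one child. This gives a phylogenetic tree $T_n$ on $\{1,\dots,n\}$.

Let $(T_n')_1^\infty$ be an independent copy of $(T_n)_1^\infty$, and mark everything belonging to it by a prime. Let $M_n$ be the size of a largest agreement set for $T_n$ and $T_n'$. The \emph{environment} $\go$ is the collection of all split vectors of both trees. For two nodes $u$ and $v$, let $\go_{u,v}$ be the environment formed by the subtree at $u$ in the first tree and the subtree at $v$ in the second. We write $(P_i)$ and $(P_j')$ for the split vectors at the two roots.

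\begin{theorem}\label{T1}
Assume \eqref{A}. Then there exist a constant $\gam\in(0,\frac12)$ and a random variable $W=W(\go)$ such that, as $n\to\infty$,
\begin{equation}\label{main}
 M_n/n^\gam\to W\qquad\text{a.s.\ and in $L^p$ for every $p<\infty$.}
\end{equation}
The limit is a.s.\ positive, is not constant, and has $\E e^{\theta W}<\infty$ for every $\theta$. It satisfies a.s.
\begin{equation}\label{fix}
\begin{split}
 W(\go)=\max\Bigl\{&\max_{\pi}\sum_{i=1}^b(P_iP'_{\pi(i)})^\gam\,W(\go_{i,\pi(i)}),\\
 &\max_i P_i^\gam\,W(\go_{i,\emptyset}),\ \max_j (P_j')^\gam\,W(\go_{\emptyset,j})\Bigr\},
\end{split}
\end{equation}
where $\pi$ ranges over the permutations of $1,\dots,b$.

Moreover, $\gam$ is the only positive exponent for which \eqref{fix} has an a.s.\ positive solution with some finite exponential moment.
\end{theorem}

\begin{corollary}\label{CY}
For two independent Yule--Harding trees with $n$ leaves, \eqref{main} holds with $0.467<\gam<\frac12$. In particular, $\E M_n\sim(\E W)n^\gam$ and $\Var M_n\sim(\Var W)n^{2\gam}$, and both constants are positive.
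\end{corollary}

\begin{corollary}\label{CB}
Theorem \ref{T1} applies to two independent beta-splitting trees \cite{Aldous96} with any parameter $\beta>-1$.
\end{corollary}

In both corollaries, the almost sure convergence refers to the coupling above, in which $T_n$ is a restriction of $T_{n+1}$.

\begin{remark}
Some condition like \eqref{A} is needed. If $\cP=(\frac12,\frac12)$, we may take one ball from each occupied square $I_u\times I'_u$ at depth $\lceil\frac12\log_2n\rceil$. This gives an agreement set of order $n^{1/2}$.
\end{remark}

\begin{remark}
We have no closed formula for $\gam$, and we do not claim that the solution of \eqref{fix} is unique up to a factor. The theorem does not cover the uniform model, nor the infinite split vectors that occur in \cite{Janson} for $\chi\ge0$.
\end{remark}

\begin{remark}
The closest result of this type known to us is the scaling limit for longest increasing subsequences of Brownian separable permutons \cite{ABBDS}, which is an optimization problem on a single random tree. With two trees, the competing terms in \eqref{fix} share subtrees, so an optimal choice is not independent of what lies below it. We handle this by a counting argument, in the manner of the bounds for greedy lattice animals \cite{CGGK}. We also use a size-biased spine, as in \cite{LPP}. The idea that unequal splits cause a loss in the Cauchy--Schwarz inequality is taken from \cite{Aldous22,BS}.
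\end{remark}

The counting argument is given in Section \ref{Saux}. It yields the order of magnitude in Section \ref{Sorder}. Theorem \ref{T1} is proved in Section \ref{Spf}, and the corollaries in Section \ref{Sbin}.

\section{Notation}\label{Snot}

We let $C$ denote positive constants that depend only on the distribution of $\cP$ and may change between occurrences. For a random variable $X$, let
\[
 \norm X:=\inf\{a>0:\E e^{|X|/a}\le2\}.
\]
This is a norm, and $\E|X|^p\le C_p\norm X^p$. By uniform integrability,
\begin{equation}\label{orlicz}
 X_j\overset{\mathrm p}\to0\ \text{ and }\ \sup_j\E e^{\theta|X_j|}<\infty\text{ for all }\theta
 \quad\Longrightarrow\quad\norm{X_j}\to0 .
\end{equation}
The symbol $\cE$ denotes a random variable with $\cE\ge0$ and $\E e^{\cE}\le2$. It too may change between occurrences, and no independence is assumed for it.

Let $a_p:=\E\sum_iP_i^p$. Then $a_p<1$ for $p>1$, and $a_p\to0$ as $p\to\infty$. For $t\ge1$, let $H(t)$ be the largest depth of a node $u$ with $|I_u|\ge1/t$. By Markov's inequality,
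\begin{equation}\label{H}
 \P(H(t)\ge k)\le t^p\,\E\sum_{|u|=k}|I_u|^p=t^pa_p^k .
\end{equation}
Since $p$ is arbitrary, $H(t)$ has all exponential moments.

We regard ball $k$ as the point $(x_k,x_k')$ in the unit square, and let the balls arrive at the times of an independent Poisson process of rate 1. This gives a Poisson process $\Pi$ on $[0,1)^2\times(0,\infty)$ that is independent of $\go$. Let $\xi:=(\go,\Pi)$. Let $M(t)=M(t,\xi)$ be the size of a largest agreement set among the balls that have arrived by time $t$.

A \emph{cell} is a pair $c=(u,v)$ of nodes, and $o:=(\emptyset,\emptyset)$ is the root cell. The \emph{area} of $c$ is $|c|:=|I_u|\,|I'_v|$. Let $\xi_c:=(\go_c,\Pi_c)$, where $\Pi_c$ consists of the points of $\Pi$ in the rectangle $I_u\times I_v'$, with the rectangle rescaled to the unit square and time multiplied by $|c|$. Thus $M(t|c|,\xi_c)$ is the size of a largest agreement set among the balls in this rectangle at time $t$.

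A \emph{move} from the cell $(u,v)$ is a set of cells of one of two kinds:
\begin{itemize}
\item a \emph{skip}, which is $\{(ui,v)\}$ or $\{(u,vj)\}$;
\item a \emph{matching}, which is a non-empty set of cells $(ui,vj)$ in which no $i$ and no $j$ is repeated.
\end{itemize}
A \emph{plan} $\gs$ is a finite rooted tree of cells, with root $o$, in which the children of each internal cell form a move from it. Let $\#\gs$ be its number of cells and $S(\gs)$ its set of leaves. Deleting a non-root cell and its descendants from a plan leaves a plan.

Two different leaves of a plan are separated at a matching. Hence their first coordinates are incomparable in $\cT_b$, and so are their second coordinates. This gives the following property, which we use repeatedly.
\begin{itemize}
\item[(I)] For a fixed plan $\gs$, the variables $\xi_c$, $c\in S(\gs)$, are independent copies of $\xi$, and they are independent of the areas of the cells of $\gs$.
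\end{itemize}

Let $t\ge1$. A plan is \emph{$t$-coarse} if all its cells have area $\ge1/t$. It is \emph{$t$-complete} if its internal cells have area $\ge1/t$ and its leaves have area $<1/t$. We define
\begin{equation}\label{KN}
 K(t):=\max\#\gs,\qquad N(t):=\max\#S(\gs),
\end{equation}
with both maxima over the $t$-coarse plans. We write $K(t,\xi_c)$ for the same quantity computed in the cell $c$.

A system $(X_c)$ of non-negative numbers, indexed by the cells, is \emph{consistent} if
\[
 X_c=\max_m\sum_{c'\in m}X_{c'}\qquad\text{for every }c,
\]
where $m$ ranges over the moves from $c$. By \eqref{H}, only finitely many cells have area $\ge1/t$. Iteration thus shows that a consistent system satisfies
\begin{equation}\label{cons}
 X_o\ge\sum_{c\in S(\gs)}X_c\quad\text{for every plan $\gs$, with equality for some $t$-complete $\gs$.}
\end{equation}

The next lemma is the usual dynamic programming recursion; cf.\ \cite{SW}.

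\begin{lemma}\label{Lrec}
For every $t$, the system $X_c=M(t|c|,\xi_c)$ is consistent.
\end{lemma}

\begin{proof}
A union of agreement sets, one in each cell of a move, is an agreement set. Conversely, let $B$ be an agreement set in the cell $(u,v)$. If $B$ lies below a single child of $u$, or of $v$, then it lies in the cell of a skip. Otherwise $u$ and $v$ are the roots of the two restrictions to $B$. Their children then partition $B$ in the same way, and the parts are agreement sets in the cells of a matching.
\end{proof}

\section{An auxiliary result}\label{Saux}

Property (I) fails for a plan chosen after looking at $\xi$. The next lemma shows that such a choice can gain only a constant per cell.

\begin{lemma}\label{Lsel}
There is a constant $C_0\ge1$ with the following property. Let $f(a,\xi)$ be a measurable real function and $\lambda$ a real number such that $\E e^{f(a,\xi)}\le e^\lambda$ for every $a\in(0,1]$. Then, for some $\cE$, a.s.\ every plan $\gs$ satisfies
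\begin{equation}\label{sel}
 \sum_{c\in S(\gs)}f(|c|,\xi_c)\le\lambda\,\#S(\gs)+C_0\,\#\gs+\cE .
\end{equation}
\end{lemma}

\begin{proof}
Let $D$ be the number of moves from a cell. A plan is determined by listing, in depth-first order, either the move or the symbol ``leaf'' for each of its cells. Hence there are at most $(D+1)^k$ plans with $k$ cells. Let $C_0:=\log(2D+2)$ and
\[
 G:=\sum_\gs\exp\Bigl(\sum_{c\in S(\gs)}f(|c|,\xi_c)-\lambda\,\#S(\gs)-C_0\,\#\gs\Bigr).
\]
By (I), $\E G\le\sum_{k\ge1}2^{-k}=1$. Take $\cE:=\log\max(G,1)$.
\end{proof}

For $t\ge1$ and $f=f(a,\xi)\ge0$, define
\[
 U_tf:=\max_\gs\sum_{c\in S(\gs),\ |c|<1/t}f(|c|,\xi_c),
\]
with the maximum over the plans whose internal cells all have area $\ge1/t$. For $f=f(\xi)\ge0$, define
\[
 L_tf:=\max_{\gs\ t\text{-coarse}}\ \sum_{c\in S(\gs)}f(\xi_c).
\]

\begin{lemma}\label{LUL}
\textup{(i)} If $\norm{f(a,\cdot)}\le A$ for all $a<1/t$, then
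\begin{equation}\label{U}
 U_tf\le CA\bigl(K(t)+\cE\bigr).
\end{equation}
\textup{(ii)} If $\P(f<\gd)\le\eps\le\frac14$, then, with the same $\cE$ for all $t\ge1$,
\begin{equation}\label{L}
 L_tf\ge\gd\Bigl(\frac{N(t)}2-\frac{C_0K(t)+\cE}{\log(1/\eps)}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
(i) The internal cells of a plan in the definition of $U_t$, if there are any, form a $t$-coarse plan. Thus $\#\gs\le1+bK(t)$. Apply Lemma \ref{Lsel} to $A^{-1}f\,\ett\{a<1/t\}$, with $\lambda=\log2$.

(ii) Let $g:=-\log(1/\eps)\ett\{f\ge\gd\}$. Then $\E e^g\le2\eps\le\eps^{1/2}$. Apply Lemma \ref{Lsel} to $g$, and consider a $t$-coarse plan with $N(t)$ leaves. By \eqref{sel}, the number of its leaves with $f(\xi_c)\ge\gd$ is at least the bracket in \eqref{L}.
\end{proof}

\section{The order of magnitude}\label{Sorder}

Let $k(t):=\E K(t)$. We begin with some simple properties of $K(t)$.

A $t$-coarse plan has at most $t$ leaves, since their rectangles are disjoint. Each of its branches has at most $1+H(t)+H'(t)$ cells. Hence, by \eqref{H},
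\begin{equation}\label{Kexp}
 \E e^{\theta K(t)}<\infty\qquad\text{for all $\theta$ and $t$}.
\end{equation}

For each $J\ge2$, fix a plan $\gs_J$ with $J$ leaves. Choose $t_J>1$ such that $\gs_J$ is $t_J$-coarse with probability at least $1-1/J$. On this event,
\begin{equation}\label{amp}
 K(tt_J)\ge\sum_{c\in S(\gs_J)}K(t,\xi_c),\qquad M(tt_J)\ge\sum_{c\in S(\gs_J)}M(t,\xi_c).
\end{equation}
By (I), the terms in each sum are i.i.d.\ and independent of the event. In particular,
\begin{equation}\label{grow}
 k(tt_J)\ge(J-1)k(t).
\end{equation}

Finally, let $s,t\ge1$ and consider a $ts$-coarse plan. Cut each of its branches at the first cell of area $<1/t$, if there is one. At most $K(t)$ cells of the plan have area $\ge1/t$. The part rooted at a cutting cell $c$ is an $s$-coarse plan for $\xi_c$. Conversely, we may attach $s$-coarse plans to the leaves of any $t$-coarse plan. Thus
\begin{equation}\label{Ksand}
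 L_t[K(s)]\le K(ts)\le K(t)+U_t[K(s)].
\end{equation}

\begin{lemma}\label{LK}
There is a constant $\gam>0$ such that, for $t\ge1$,
\begin{equation}\label{Korder}
 C^{-1}t^\gam\le\E N(t)\le k(t)\le\norm{K(t)}\le Ct^\gam .
\end{equation}
Furthermore, there is $\eps_0>0$ such that every $f\ge0$ with $\P(f<\gd)\le\eps_0$ satisfies
\begin{equation}\label{EL}
 \E L_tf\ge C^{-1}\gd\,k(t).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: $\norm{K(t)}\le Ck(t)$.}
By \eqref{Ksand}, \eqref{U} and $K(s)\ge1$, there is a constant $C_1\ge1$ such that
\begin{equation}\label{sub}
 K(ts)\le C_1\norm{K(s)}\bigl(K(t)+\cE\bigr),\qquad s,t\ge1.
\end{equation}
We use the following elementary fact:
\begin{equation}\label{elem}
 X\ge0,\quad \E e^{X/a}\le A\quad\Longrightarrow\quad\norm X\le4a+A\E X.
\end{equation}
To see this, let $d:=4a+A\E X$. Then $Xe^{2X/d}\le2ae^{X/a}$, and the Cauchy--Schwarz inequality gives
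\[
 \E e^{X/d}-1\le d^{-1}\E\bigl(Xe^{X/d}\bigr)\le d^{-1}(2aA\E X)^{1/2}\le1 .
\]

Fix $J\ge16C_1+1$ and let $t_*:=t_J$. By \eqref{sub} and \eqref{Kexp}, we may apply \eqref{elem} to $X=K(t_*s)$, with $a=2C_1\norm{K(s)}$ and with $A=(2\E e^{K(t_*)})^{1/2}$, which does not depend on $s$. Using also \eqref{grow}, we obtain
\[
 \frac{\norm{K(t_*s)}}{k(t_*s)}\le\frac12\,\frac{\norm{K(s)}}{k(s)}+A .
\]
The ratio $\norm{K(s)}/k(s)$ is bounded on $[1,t_*]$, and hence on $[1,\infty)$. Now \eqref{sub} yields
\begin{equation}\label{ksub}
 k(ts)\le Ck(t)k(s).
\end{equation}

\emph{Step 2: $k(t)\le C\E N(t)$.}
Take a $tt_*$-coarse plan with $K(tt_*)$ cells, and cut it at area $1/t$ as above. The resulting plan $\gs$ has at most $K(tt_*)$ cells and at most $N(tt_*)$ leaves, and
\[
 K(tt_*)\le K(t)+\sum_{c\in S(\gs)}K(t_*,\xi_c).
\]
Lemma \ref{Lsel} applies to $f=2C_0K(t_*)$, by \eqref{Kexp}. It bounds the last sum by $CN(tt_*)+\frac12K(tt_*)+\frac12\cE$. Thus, with the same $\cE$ for all $t\ge1$,
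\begin{equation}\label{KvsN}
 K(tt_*)\le2K(t)+CN(tt_*)+\cE .
\end{equation}
Take expectations, and use $k(t)\le k(tt_*)/16$ and $N\ge1$. This proves the claim for arguments $\ge t_*$, and it is trivial for smaller ones. Taking expectations in \eqref{L}, with $\eps=\eps_0$ small enough, we now obtain \eqref{EL}.

\emph{Step 3: the lower tail.}
By Step 1 and the Paley--Zygmund inequality, $\P(K(s)\ge k(s)/2)\ge q$ for some $q>0$ and all $s\ge1$. Hence \eqref{amp} shows that, for any $J$ and $s\ge t_J$,
\[
 \P\bigl(K(s)<\tfrac12k(s/t_J)\bigr)\le1/J+(1-q)^J .
\]
Choose $J$ such that this is at most $\eps_0$. By \eqref{ksub}, $k(s/t_J)\ge k(s)/(Ck(t_J))$. Since also $K(s)\ge1$, there is $\gd>0$ such that $\P(K(s)<\gd k(s))\le\eps_0$ for all $s\ge1$. Then \eqref{Ksand} and \eqref{EL} give
\begin{equation}\label{ksuper}
 k(ts)\ge C^{-1}k(t)k(s).
\end{equation}

By \eqref{ksub} and \eqref{ksuper}, the increasing function $\log k(e^x)$ is subadditive after adding a constant, and superadditive after subtracting one. Fekete's lemma gives $\log k(e^x)=\gam x+O(1)$ for some $\gam$. Finally, \eqref{grow} shows that $t_*^\gam\ge16$, so $\gam>0$.
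\end{proof}

From now on, $\gam$ is this exponent.

\begin{lemma}\label{LM}
For $t\ge1$ we have $C^{-1}t^\gam\le\E M(t)\le\norm{M(t)}\le Ct^\gam$. Furthermore,
\begin{align}
 &\sup_{t\ge1}\E\exp\bigl(\theta M(t)/t^\gam\bigr)<\infty\qquad\text{for every }\theta,\label{Mexp}\\
 &\lim_{\gd\to0}\limsup_{t\to\infty}\P\bigl(M(t)<\gd t^\gam\bigr)=0.\label{Mlow}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{Lrec} and \eqref{cons}, for $t\ge1$ and $s>0$,
\begin{equation}\label{Msand}
 L_t[M(s)]\le M(ts)\le U_t[M(s)].
\end{equation}
The variable $M(s)$ is at most the number of balls, which is Poisson with mean $s$, and $\P(M(s)<1)=e^{-s}$. The upper bound follows from \eqref{U} and \eqref{Korder} with $s=1$. The lower bound follows from \eqref{EL} with $s=\log(1/\eps_0)$.

Next, \eqref{Msand} and \eqref{U} give, for $1\le r\le t$,
\[
 M(t)/t^\gam\le Cr^{-\gam}\bigl(K(r)+\cE\bigr).
\]
Given $\theta$, choose $r$ with $C\theta r^{-\gam}\le\frac12$. Then \eqref{Mexp} follows from \eqref{Kexp} and the Cauchy--Schwarz inequality. (For $t\le r$, use the Poisson bound.) Finally, \eqref{Mlow} follows from the Paley--Zygmund inequality and \eqref{amp}, as in Step 3 above.
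\end{proof}

Note that $\gam\le1$, since $\E M(t)\le t$.

\section{Proof of Theorem \ref{T1}}\label{Spf}

Let $\bM(t):=\E(M(t)\mid\go)$, and define for $s\in\R$
\[
 Z(s):=e^{-\gam s}M(e^s),\qquad \bZ(s):=e^{-\gam s}\bM(e^s).
\]
We first construct a subsequential limit of $Z(s_j+\cdot)$. We then show that it does not depend on time, and finally that $Z$ stays close to it.

\begin{lemma}\label{Lcomp}
There exist a sequence $s_j\to\infty$ and a measurable function $Y(s)=Y(s,\go)$ with the following properties.
\begin{enumerate}
\item[(i)] A.s., $\bZ(s_j+\cdot)\to Y$ locally uniformly, $Y>0$, and $\log Y$ is $1$-Lipschitz in $s$.
\item[(ii)] $\sup_s\E e^{\theta Y(s)}<\infty$ for every $\theta$, and $\sup_s\P(Y(s)<\gd)\to0$ as $\gd\to0$.
\item[(iii)] A.s., the system $X_c=|c|^\gam Y(s+\log|c|,\go_c)$ is consistent for every $s$.
\end{enumerate}
Moreover,
\begin{equation}\label{noise}
 \E\bigl(Z(s)-\bZ(s)\bigr)^2\le Ce^{-\gam s},\qquad s\ge0.
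\end{equation}
\end{lemma}

\begin{proof}
A subset of an agreement set is an agreement set. Keeping each ball with probability $\theta\le1$, we see that $\theta\bM(t)\le\bM(\theta t)\le\bM(t)$. Hence $\log\bZ$ is $1$-Lipschitz.

Adding a ball increases $M(t)$ by 0 or 1. Removing a ball can decrease $M(t)$ only if the ball belongs to a given largest agreement set. The Poincar\'e inequality and the Mecke equation for Poisson processes \cite[Theorems 18.7 and 4.1]{LP} therefore give $\Var(M(t)\mid\go)\le\bM(t)$. This proves \eqref{noise}.

Let $\cF_k$ be generated by the split vectors at depths $<k$ in both trees. Condition on $\cF_k$ and $\Pi$. Then $M(t)$ is a function of the $2b^k$ independent families of split vectors in the subtrees rooted at depth $k$. Let $B$ be a largest agreement set, and let $n_u$ be the number of its balls in the strip $I_u\times[0,1)$, for $|u|=k$. Resampling the subtree at $u$ does not affect the balls outside this strip, so it decreases $M(t)$ by at most $n_u$. We have $\sum_un_u=M(t)$, and
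\[
 n_u\le M^*:=\max_{|u|=k}M\bigl(t|I_u|,\xi_{(u,\emptyset)}\bigr).
\]
The second tree is symmetric. The Efron--Stein inequality, in the form $\Var X\le\E\sum_i(X-X^{(i)})_+^2$ \cite[Theorem 3.1]{BLM}, thus yields
\[
 \E\bigl(M(t)-\E(M(t)\mid\cF_k,\Pi)\bigr)^2\le2\E\bigl(M(t)M^*\bigr).
\]
Fix $p\ge2$ with $\gam p>1$. By Lemma \ref{LM}, $\E(M^*)^p\le C(b^k+t^{\gam p}a_{\gam p}^k)$. Taking conditional expectations given $\go$, which is independent of $\Pi$, we conclude that
\begin{equation}\label{ES}
 \limsup_{t\to\infty}t^{-2\gam}\E\bigl(\bM(t)-\E(M(t)\mid\cF_k)\bigr)^2\le Ca_{\gam p}^{k/p}.
\end{equation}
The right-hand side tends to 0 as $k\to\infty$.

For fixed $k$, $\E(M(t)\mid\cF_k)$ is a function of the $2b^k$ lengths $|I_u|$ and $|I'_v|$ at depth $k$. It depends on them only through the intensities $t|I_u||I'_v|$ of balls in the cells at this depth. By thinning as above, if each length changes by a factor in $[\theta,1/\theta]$, then the function changes by a factor in $[\theta^2,\theta^{-2}]$. After division by $t^\gam$, these functions have bounded means for $t\ge1$. They are therefore uniformly bounded and equicontinuous on each set where all lengths are at least $\gd$. The Arzel\`a--Ascoli theorem and \eqref{Mexp} show that they form a relatively compact set in $L^2$. By \eqref{ES} and a diagonal argument, every sequence of values $s\to\infty$ has a subsequence along which $\bZ(s)$ converges in $L^2$.

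Another diagonal argument gives $s_j\to\infty$ such that $\bZ(s_j+s)$ converges a.s.\ for every rational $s$. The limits are positive by \eqref{Mlow} and \eqref{noise}, so the Lipschitz property gives (i). By \eqref{noise}, $Z(s_j+s)\to Y(s)$ in probability for every $s$. Thus (ii) follows from \eqref{Mexp} and \eqref{Mlow}.

Finally, the system $|c|^\gam Z(s_j+s+\log|c|,\xi_c)$ is consistent by Lemma \ref{Lrec}. Since $\xi_c$ is independent of $|c|$, each of its terms converges in probability to the corresponding term in (iii). This proves (iii) for each fixed $s$, and then for all $s$ by continuity.
\end{proof}

Call a pair $z=(s,\go)$ a \emph{state}, and let $z^c:=(s+\log|c|,\go_c)$. By Lemma \ref{Lcomp}(iii),
\begin{equation}\label{Yrec}
 Y(z)=\max_m\sum_{c\in m}|c|^\gam Y(z^c),
\end{equation}
where $m$ ranges over the moves from $o$. Let $m(z)$ be the first maximizing move in some fixed order. Since $Y>0$, it is either a skip or a perfect matching.

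The \emph{spine} is the Markov chain $(z_k)_0^\infty$ that goes from $z$ to $z^c$ with probability $|c|^\gam Y(z^c)/Y(z)$, for $c\in m(z)$. We start it at $z_0=(r,\go)$, where $r\in\R$ is fixed and $\go$ has its usual distribution biased by $Y(r,\go)$. Let $\Q$ be the resulting probability measure. The distributions of $\go$ under $\P$ and $\Q$ have the same null sets.

Let $\kappa_t$ be the first step at which the time coordinate is less than $r-\log t$. Then $\kappa_t<\infty$, and $\kappa_t\to\infty$ as $t\to\infty$. The next lemma says that the spine seldom sees rare environments, although it is chosen by optimization.

\begin{lemma}\label{Lspine}
For every $\eps>0$ there is $\eps'>0$ such that, if $B$ is a measurable set of states with $\sup_s\P((s,\go)\in B)\le\eps'$, then $\Q(z_{\kappa_t}\in B)\le\eps$ for all $t\ge1$.
\end{lemma}

\begin{proof}
Iterate the moves $m(\cdot)$ from $z_0$ until the areas are below $1/t$. This gives a $t$-complete plan $\gs$. Given $\go$, the spine passes through its leaf $c$ with probability $|c|^\gam Y(z_0^c)/Y(z_0)$. Hence, by \eqref{U} and \eqref{Korder},
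\[
 \Q(z_{\kappa_t}\in B)=\frac1{\E Y(r)}\E\sum_{c\in S(\gs)}|c|^\gam(Y\ett_B)(z_0^c)
 \le C\sup_s\norm{(Y\ett_B)(s,\cdot)}.
\]
The right-hand side is small when $\eps'$ is, by Lemma \ref{Lcomp}(ii) and \eqref{orlicz}.
\end{proof}

The $1$-Lipschitz functions on $\R$ that vanish at 0 form a compact space under locally uniform convergence. Let $d$ be a metric for it. The \emph{profile} of a $1$-Lipschitz function $\ell$ at $a$ is the element $\ell(a+\cdot)-\ell(a)$ of this space. For $z=(s,\go)$, let $\rho(z)$ be the profile of $\log Y(\cdot,\go)$ at $s$.

\begin{lemma}\label{Lres}
Let $\pi$ be a permutation, $c_i:=(i,\pi(i))$ and $\eta>0$. Then, with $z=(s,\go)$,
\[
 \lim_{\gd\to0}\sup_s\P\Bigl(d\bigl(\rho(z^{c_1}),\rho(z^{c_2})\bigr)\le\gd,\ d\bigl(\rho(z^{c_1}),0\bigr)\ge\eta\Bigr)=0 .
\]
\end{lemma}

\begin{proof}
Suppose that the probability stays bounded away from 0 along sequences $\gd_j\to0$ and $r_j$ of values of $\gd$ and $s$. The pairs of functions
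\[
 \bigl(\log Y(r_j+\cdot,\go_{c_1}),\ \log Y(r_j+\cdot,\go_{c_2})\bigr)
\]
are tight in $C(\R)^2$ by Lemma \ref{Lcomp}. They are independent of $(A_1,A_2):=(\log|c_1|,\log|c_2|)$. Let $(\ell_1,\ell_2)$ be a subsequential limit in distribution, taken independent of $(A_1,A_2)$. By the portmanteau theorem, with positive probability the profile of $\ell_1$ at $A_1$ is non-zero and equals the profile of $\ell_2$ at $A_2$. On this event,
\begin{equation}\label{period}
 \ell_1(\cdot+A_1-A_2)-\ell_2\quad\text{is constant}.
\end{equation}

The numbers $g$ for which $\ell_1(\cdot+g)-\ell_1$ is constant form a closed subgroup $G$ of $\R$. If $G=\R$, then $\ell_1$ is affine. Fatou's lemma gives $\sup_h\E e^{\ell_1(h)}<\infty$, so a.s.\ $\ell_1$ is not affine with a non-zero slope. If the slope is zero, then all profiles of $\ell_1$ vanish. Thus $G$ is countable a.s.\ on the event above.

Given $\ell_1$ and $\ell_2$, \eqref{period} confines $A_1-A_2$ to one coset of $G$. But
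\[
 A_1-A_2=\log(P_1/P_2)+\log(P'_{\pi(1)}/P'_{\pi(2)})
\]
has no atoms, by \eqref{A}. Hence the event has probability 0, a contradiction.
\end{proof}

\begin{lemma}\label{Lconst}
A.s., $Y(s)$ does not depend on $s$.
\end{lemma}

\begin{proof}
Let $\rho_k:=\rho(z_k)$. Fix $h$, and use the move $m(s,\go)$ in \eqref{Yrec} for the state $(s+h,\go)$. This shows that, given $\go$, the ratio $\exp\rho_k(h)$ is a supermartingale along the spine. It takes values in $[e^{-|h|},e^{|h|}]$. Considering rational $h$, we see that $\rho_k$ converges $\Q$-a.s.\ to some $\rho_\infty$.

We claim that $\rho_\infty=0$ a.s. The claim and the supermartingale inequality give $Y(r+h)\ge Y(r)$ a.s. Since $r$ and $h$ are arbitrary, this proves the lemma.

Let $\eta>0$, $J\ge1$ and $0<\gd<\eta$. From a state $z$, the spine is deterministic as long as its moves are skips. Call $z$ \emph{good} if one of its first $J$ moves is a matching, and the first such matching satisfies both of the following.
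\begin{enumerate}
\item[(a)] Each of its $b$ children is chosen with probability at least $\gd$.
\item[(b)] Either two of the children have profiles at distance more than $\gd$, or all their profiles are within $2\eta$ of 0.
\end{enumerate}

We first show that $\sup_s\P((s,\go)\text{ is not good})$ can be made arbitrarily small. If the first $J$ moves are skips, then $Y(z)=|c|^\gam Y(z^c)$ for some cell $c$ reached by $J$ skips. Choose $p$ with $2a_{\gam p}<1$. Summing over all sequences of $J$ skips, we find
\[
 \E\max_c\bigl(|c|^\gam Y(z^c)\bigr)^p\le C(2a_{\gam p})^J .
\]
By the lower tail bound in Lemma \ref{Lcomp}(ii), the probability of $J$ skips is thus uniformly small for large $J$. Fix such a $J$. There are then finitely many possibilities for the cell at which the matching is made, and for the permutation. For each of them, condition on the area of the cell. The probability that (a) fails tends to 0 as $\gd\to0$, uniformly in $s$, by Lemma \ref{Lcomp}(ii) and $P_i>0$. If (b) fails, then the event in Lemma \ref{Lres} occurs, so the same holds for (b).

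Given $\eps>0$, Lemma \ref{Lspine} thus lets us choose $J$ and $\gd$ such that $z_{\kappa_t}$ is good with $\Q$-probability at least $1-\eps$, for every $t$.

Suppose that $z_{\kappa_t}$ is good and that the first alternative in (b) holds. Then the profile of some child is at distance more than $\gd/2$ from that of its parent. By (a), with conditional probability at least $\gd$, we have $d(\rho_k,\rho_{k+1})>\gd/2$ for some $k\ge\kappa_t$. Since $\rho_k$ converges, the probability of this case tends to 0 as $t\to\infty$.

In the second alternative, $d(\rho_k,0)\le2\eta$ for some $k\ge\kappa_t$. Letting $t\to\infty$, we obtain $\Q(d(\rho_\infty,0)\le2\eta)\ge1-\eps$. This proves the claim, since $\eps$ and $\eta$ are arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $W:=Y(0)$. By Lemmas \ref{Lcomp} and \ref{Lconst}, $W$ is a.s.\ positive and has all exponential moments, and the system $|c|^\gam W(\go_c)$ is consistent. In particular, \eqref{fix} holds.

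\emph{Step 1: a stability estimate.}
Let
\[
 \eps_j:=\sup_{y<s_j}e^{\gam(y-s_j)}\norm{Z(y)-W}.
\]
We claim that $\eps_j\to0$. Fix $R>0$. For $s_j-R\le y<s_j$, the norm tends to 0 uniformly, by Lemma \ref{Lcomp}(i), \eqref{noise}, \eqref{Mexp} and \eqref{orlicz}. For $0\le y<s_j-R$, the term is at most $Ce^{-\gam R}$. For $y<0$, it is at most $e^{-\gam s_j}(\norm{M(1)}+\norm W)$. The claim follows, since $R$ is arbitrary.

Let $s\ge s_j$ and $t:=e^{s-s_j}$. Apply \eqref{cons} to the two consistent systems $|c|^\gam Z(s+\log|c|,\xi_c)$ and $|c|^\gam W(\go_c)$. This gives $|Z(s)-W|\le t^{-\gam}U_tf$, where
\[
 f(a,\xi):=(ta)^\gam\bigl|Z(s+\log a,\xi)-W(\go)\bigr|.
\]
We have $\norm{f(a,\cdot)}\le\eps_j$ for $a<1/t$. Hence \eqref{U} yields
\begin{equation}\label{stab}
 |Z(s)-W|\le C\eps_j\,t^{-\gam}\bigl(K(t)+\cE\bigr),
\end{equation}
where $\cE$ may depend on $s$ and $j$.

\emph{Step 2: $K^*:=\sup_{t\ge1}t^{-\gam}K(t)<\infty$ a.s.}
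By \eqref{cons}, $L_tW\le t^\gam W$. Given $\eps\le\frac14$, choose $\gd>0$ with $\P(W<\gd)\le\eps$. Then \eqref{L} gives
\[
 N(t)\le\frac2\gd\,t^\gam W+\frac{2(C_0K(t)+\cE)}{\log(1/\eps)},\qquad t\ge1 .
\]
Substitute this, with $tt_*$ in place of $t$, into \eqref{KvsN}. If $\eps$ is small enough, we obtain
\[
 K(tt_*)\le4K(t)+Ct^\gam W+X,\qquad t\ge1,
\]
where $X$ is a finite random variable that does not depend on $t$. Since $t_*^\gam\ge16$ and $K$ is increasing, it follows that $K^*<\infty$.

\emph{Step 3: convergence.}
Fix $h>0$ and $j$, and let $s\to\infty$ through the multiples of $h$. By the Borel--Cantelli lemma, the term $t^{-\gam}\cE$ in \eqref{stab} tends to 0 a.s. Hence $\limsup|Z(s)-W|\le C\eps_jK^*$. Letting $j\to\infty$, we see that $Z(s)\to W$ a.s.\ along the multiples of $h$. Since $M(t)$ is increasing and $h$ is arbitrary, $M(t)/t^\gam\to W$ a.s.

We have $M_n=M(\tau_n)$, where $\tau_n$ is the arrival time of ball $n$, and $\tau_n/n\to1$ a.s. This gives the almost sure convergence in \eqref{main}. The event $\{\tau_n\le2n\}$ is independent of $M_n$ and has probability at least $\frac12$. Thus $\E M_n^p\le2\E M(2n)^p\le C_pn^{\gam p}$ for every $p$, and the convergence in $L^p$ follows.

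\emph{Step 4: $\gam<\frac12$.}
Suppose that $\gam\ge\frac12$. For a perfect matching, the Cauchy--Schwarz inequality gives
\[
 \sum_i(P_iP'_{\pi(i)})^\gam\le\sum_i(P_iP'_{\pi(i)})^{1/2}\le1.
\]
Equality requires $P_i=P'_{\pi(i)}$ for all $i$, which has probability 0 by \eqref{A}. A skip has area less than 1. Hence
\[
 \varphi(\go):=1-\max_m\sum_{c\in m}|c|^\gam>0\qquad\text{a.s.}
\]
Regard $W$ and $\varphi$ as functions of the state. Along the spine,
\[
 \E_{\Q}\bigl(1/W(z_{k+1})\bigm|z_0,\dots,z_k\bigr)\le\frac{1-\varphi(z_k)}{W(z_k)} .
\]
Given $z_0$, the sum $\sum_k\varphi(z_k)/W(z_k)$ therefore has mean at most $1/W(z_0)$. Thus its terms tend to 0, $\Q$-a.s. On the other hand, $\varphi/W>0$ a.s., so Lemma \ref{Lspine} gives $\gd>0$ such that
\[
 \Q\bigl(\varphi(z_{\kappa_t})/W(z_{\kappa_t})<\gd\bigr)\le\tfrac12\qquad\text{for all }t.
\]
This is a contradiction.

\emph{Step 5: the remaining claims.}
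Let $(p_i)$ be a point in the support of $\cP$ with positive coordinates. Since $2\gam<1$, we have $\sum_ip_i^{2\gam}>1$. With positive probability both root vectors are close to $(p_i)$, and then $\sum_i(P_iP_i')^\gam>1$. Hence no positive constant solves \eqref{fix}, and $W$ is not constant.

Finally, let $V>0$ with $\norm V<\infty$ solve \eqref{fix} with an exponent $\theta>0$ in place of $\gam$. The system $|c|^\theta V(\go_c)$ is consistent, so \eqref{cons} gives
\[
 L_tV\le t^\theta V\le U_tV .
\]
By \eqref{U}, \eqref{EL} and \eqref{Korder}, both bounds have means of order $t^\gam$. Thus $\theta=\gam$.
\end{proof}

\section{The case $b=2$: Yule--Harding and beta-splitting trees}\label{Sbin}

\begin{proof}[Proof of Corollary \ref{CB}]
Let $b=2$, and let $P_1$ have the Beta distribution with both parameters $\beta+1$. Then \eqref{A} holds. The first split of $n\ge2$ balls that is not trivial sends $i$ of them to the left with probability proportional to
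\[
 \binom ni\int_0^1x^{i+\beta}(1-x)^{n-i+\beta}\,\mathrm dx,\qquad1\le i\le n-1.
\]
Given $i$, these balls form a uniformly random subset, and the two subtrees are independent trees of the same kind. This is the definition of the beta-splitting model in \cite{Aldous96}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CY}]
The case $\beta=0$ has $\cP=(U,1-U)$ with $U$ uniform on $(0,1)$. The number $i$ above is then uniform on $\{1,\dots,n-1\}$, and $T_n$ is the Yule--Harding tree \cite{Aldous96}. By Theorem \ref{T1}, it remains only to prove the lower bound for $\gam$.

In \eqref{fix}, choose the matching that pairs the larger part of the first tree with the larger part of the second. This choice depends only on the two root vectors, and these are independent of the variables $W(\go_{i,j})$. Taking expectations and dividing by $\E W$, we obtain
\begin{equation}\label{lower}
\begin{split}
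 1&\ge\bigl(\E\max(U,1-U)^\gam\bigr)^2+\bigl(\E\min(U,1-U)^\gam\bigr)^2\\
 &=\frac{(2-2^{-\gam})^2+2^{-2\gam}}{(1+\gam)^2}.
\end{split}
\end{equation}
The right-hand side is decreasing in $\gam$. At $\gam=0.467$, the numerator is $2.1529\ldots$ and the denominator is $2.1520\ldots$, so \eqref{lower} fails there. Hence $\gam>0.467$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBDS}
Arka Adhikari, Jacopo Borga, Thomas Budzinski, William Da Silva and Delphin S\'enizergues.
The longest increasing subsequence of Brownian separable permutons.
Preprint, 2025. \texttt{arXiv:2506.19123}

\bibitem{Aldous96}
David Aldous.
Probability distributions on cladograms.
\emph{Random Discrete Structures}, 1--18, IMA Vol. Math. Appl. 76, Springer, New York, 1996.

\bibitem{Aldous22}
David Aldous.
On the largest common subtree of random leaf-labeled binary trees.
\emph{SIAM J. Discrete Math.} \textbf{36} (2022), 299--314.

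\bibitem{Angel}
Omer Angel, Caelan Atamanchuk, Anna Brandenberger, Serte Donderwinkel and Robin Khanfir.
The largest common subtree of two random trees.
Preprint, 2026. \texttt{arXiv:2601.00119}

\bibitem{Baumler}
Johannes B\"aumler, C\'eline Kerriou, Bas Lodewijks, James Martin, Emil Powierski, Mikl\'os Z. R\'acz and Anirudh Sridhar.
On the largest common subtree of uniform attachment trees.
Preprint, 2026. \texttt{arXiv:2609.30098}

\bibitem{Bernstein}
Daniel I. Bernstein, Lam Si Tung Ho, Colby Long, Mike Steel, Katherine St.~John and Seth Sullivant.
Bounds on the expected size of the maximum agreement subtree.
\emph{SIAM J. Discrete Math.} \textbf{29} (2015), 2065--2074.

\bibitem{BLM}
St\'ephane Boucheron, G\'abor Lugosi and Pascal Massart.
\emph{Concentration Inequalities}. Oxford Univ. Press, Oxford, 2013.

\bibitem{BMS}
David Bryant, Andy McKenzie and Mike Steel.
The size of a maximum agreement subtree for random binary trees.
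\emph{Bioconsensus}, 55--65, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 61, Amer. Math. Soc., Providence, RI, 2003.

\bibitem{BS}
Thomas Budzinski and Delphin S\'enizergues.
Maximum agreement subtrees and H\"older homeomorphisms between Brownian trees.
\emph{J. \'Ec. polytech. Math.} \textbf{11} (2024), 395--430.

\bibitem{CGGK}
J. Theodore Cox, Alberto Gandolfi, Philip S. Griffin and Harry Kesten.
Greedy lattice animals I: Upper bounds.
\emph{Ann. Appl. Probab.} \textbf{3} (1993), 1151--1169.

\bibitem{Devroye}
Luc Devroye.
Universal limit laws for depths in random trees.
\emph{SIAM J. Comput.} \textbf{28} (1999), 409--432.

\bibitem{Janson}
Svante Janson.
Random recursive trees and preferential attachment trees are random split trees.
\emph{Combin. Probab. Comput.} \textbf{28} (2019), 81--99.

\bibitem{Khezeli}
Ali Khezeli.
An improved lower bound on the largest common subtree of random leaf-labeled binary trees.
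\emph{SIAM J. Discrete Math.} \textbf{38} (2024).

\bibitem{LP}
G\"unter Last and Mathew Penrose.
\emph{Lectures on the Poisson Process}. Cambridge Univ. Press, Cambridge, 2018.

\bibitem{LPP}
Russell Lyons, Robin Pemantle and Yuval Peres.
Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes.
\emph{Ann. Probab.} \textbf{23} (1995), 1125--1138.

\bibitem{MS}
Pratik Misra and Seth Sullivant.
Bounds on the expected size of the maximum agreement subtree for a given tree shape.
\emph{SIAM J. Discrete Math.} \textbf{33} (2019), 2316--2325.

\bibitem{SW}
Mike Steel and Tandy Warnow.
Kaikoura tree theorems: computing the maximum agreement subtree.
\emph{Inform. Process. Lett.} \textbf{48} (1993), 77--82.

\end{thebibliography}
\end{document}
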